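# Non-round self-shrinking spheres and non-flat self-shrinking Euclidean spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brendle proved that an embedded self-shrinking 2-sphere in $\mathbb R^3$ is round, and that a properly embedded self-shrinker diffeomorphic to $\mathbb R^2$ is flat. We show that both statements fail in high dimensions. We construct non-round embedded self-shrinking $n$-spheres in $\mathbb R^{n+1}$ for all $n$ in an arithmetic progression, and non-flat embedded self-shrinkers diffeomorphic to $\mathbb R^n$ for all large $n$. The proof is not computer-assisted.

## 1. Introduction

A hypersurface $\Sigma\subset\mathbb R^{n+1}$ is a *self-shrinker* if $H=\langle X,\nu\rangle$, that is, if it is minimal for the weight $e^{-|X|^2/2}$. Then $\sqrt{-2t}\,\Sigma$ is an ancient mean curvature flow. Shrinkers model the singularities of the flow [Hu]. Closed non-round shrinkers also generate nonconvex ancient flows that are not solitons. Bourni, Langford and Mramor [BLM] showed this for the shrinking doughnut; see [CM, CCMS] for general constructions.

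A basic question is whether the simplest shrinkers are determined by their topology. The best known results are the following.

- For $n=1$, the only closed embedded shrinker is the circle [AL].
- For $n=2$, Brendle [Br] proved that an embedded shrinking sphere is round. He also proved Ilmanen's "wiggly plane" conjecture, that a properly embedded shrinker diffeomorphic to $\mathbb R^2$ is flat.
- For $n\ge3$, an embedded shrinking sphere is round if it is mean convex [Hu] or rotationally symmetric [KM]. An entire shrinking graph is flat [Wa].
- Non-round *immersed* shrinking spheres exist [Dr]. The closed embedded examples of [An, Mc, Ri] have the form $S^1\times M$.

Whether an embedded shrinking sphere of dimension $n\ge3$ must be round is raised in [DLN, §7], where it is stated for $n=3$. To my knowledge it was open in every dimension $n\geq 3$. The corresponding question for tori in $\mathbb R^3$ was recently answered negatively by Palasek [Pa]. The analogue for minimal hypersurfaces of the sphere is Chern's spherical Bernstein problem [Hs, To, QWZ]. Cones over non-equatorial minimal hyperspheres are shrinkers homeomorphic to $\mathbb R^n$, but they are singular.

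We prove that there is an integer $m_0$ for which the following hold.

**Theorem A.** *If $8^{m_0}$ divides $n+1$, then $\mathbb R^{n+1}$ contains a smooth closed embedded self-shrinker that is smoothly isotopic to the round $S^n$ but is not round. If $8^{m_0+j}$ divides $n+1$, there are at least $j+1$ pairwise non-congruent such shrinkers.*

**Theorem B.** *For every $n\ge3m_0$, $\mathbb R^{n+1}$ contains a smooth, properly embedded, non-flat self-shrinker diffeomorphic to $\mathbb R^n$. If $3$ divides $n$, it can be taken to be asymptotically conical, and a graph outside a compact set.*

Thus an embedded, unknotted sphere can flow smoothly from time $-\infty$ and contract to a point without ever being mean convex. We do not compute $m_0$. Low dimensions, and for spheres the dimensions outside the progression, remain open.

**Outline.** In §2 we find a rotationally symmetric hypersurface in $\mathbb R_x\times\mathbb R^3_z$ that is minimal for the *anisotropic* weight $e^{-x^2/2-|z|^2}$. It is diffeomorphic to $\mathbb R^3$ but has two folds over $\mathbb R^3_z$. In §3 we show that it has no non-radial Jacobi fields.

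This weight is the high-dimensional limit of the Gaussian weight, when $x$ is a rescaled radius and $z$ consists of three quartic spherical harmonics. The harmonics come from Clifford systems [FKM], composed with a group action as in Radeschi's foliations [Ra]. In §§4–6 we insert a large piece of the model into the round sphere and complete it by a radial graph.

## 2. The model hypersurface

### 2.1. Identities

Consider the hypersurface $|z|=h(x)$ in $\mathbb R\times\mathbb R^3$. Write $h'=\tan\alpha$ with $|\alpha|<\pi/2$, and set
$$q=h^2,\quad w=hh',\quad \theta=h\alpha',\quad D=\cos^2\alpha,\quad \sigma=\sin^2\alpha,\quad W=1+2/q .$$
The hypersurface is minimal for $e^{-x^2/2-|z|^2}$ exactly when
$$\alpha'=xh'+2/h-2h,\qquad\text{that is,}\qquad \theta=xw+2-2q. \tag{2.1}$$
This equation is invariant under $x\mapsto-x$, and $h\equiv1$ is a solution. By ODE uniqueness, all critical points of any other solution are nondegenerate. Maxima have $q>1$ and minima have $q<1$.

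Differentiating gives
$$\alpha''=x\alpha'/D-Wh',\qquad Dh'''=xh''+(2\alpha'^2-W)h', \tag{2.2}$$
$$Dw'=\theta+\sigma,\qquad \theta'=xw'-3w=x\theta/D+(\theta-2-q)h'/h, \tag{2.3}$$
$$xq\,\theta'=\theta qx^2+(\theta+2q-2)\big[(\theta-2)(\theta+1)+(2\theta-1)q\big]. \tag{2.4}$$
For the operator $\mathcal P=D\,\partial_x^2-x\,\partial_x+3$ we get
$$\mathcal Pw=\frac{2\theta(\theta+1)}{q}\,w,\qquad \mathcal P\alpha=3\alpha-W\sin\alpha\cos\alpha,\qquad \mathcal P\big(F(h)\big)=\sigma F''+\Big(\frac2h-2h\Big)F'+3F. \tag{2.5}$$

We will use three consequences.

**(a)** *If $h'>0$ and $\theta\le0$ at some point, then $h$ has a later critical point, and $\theta<0$ in between.* Indeed, by (2.3), $\theta'<0$ at any zero of $\theta$ where $h'>0$. By (2.2), $\alpha$ is then decreasing and concave for $x\ge0$ until it vanishes.

**(b)** *While $h'>0$, the function $\theta$ can cross the value $2$ only upwards.* Indeed, $\theta=2$ gives $xw=2q>0$, and then $\theta'>0$ by (2.4).

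**(c)** *If $x<0$, $\theta=-2$ and $\theta'\le0$, then $x^2<1.352$.* Indeed, (2.4) gives $x^2\le 14-5q-8/q\le14-4\sqrt{10}$.

Put $G(q)=q^2e^{2-2q}$. This function increases to $G(1)=1$ and then decreases. Define the *amplitude* $E=1-D\,G(q)$. Then $\sigma\le E<1$ and $E'=2x\sigma G$. Hence $E$ is smallest at $x=0$, and
$$E(x_1)\le E(x)\le E(x_1)\,e^{x^2-x_1^2}\qquad\text{for $x_1$ between $0$ and $x$.} \tag{2.6}$$
A solution continues as long as $E$ stays away from $1$. We need these values:

| $q$ | $0.32$ | $0.4$ | $1/2$ | $7/8$ | $8/9$ | $3/2$ | $2$ |
|---|---|---|---|---|---|---|---|
| $G(q)$ | $0.3989\ldots$ | $0.5312\ldots$ | $0.6795\ldots$ | $0.9830\ldots$ | $0.9867\ldots$ | $0.8277\ldots$ | $0.5413\ldots$ |

For $\xi<0$, let $h=h_\xi$ be the maximal solution whose hypersurface closes up smoothly on the axis at $x=\xi$. Near this *tip* the hypersurface is the graph $x=\xi-\xi|z|^2/6+O(|z|^4)$, and it depends smoothly on $\xi$. At the tip, $\theta\to-1$.

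By (a), $h$ has a first critical point $a$, and $\theta<0$ on $(\xi,a]$. We denote the second critical point by $b$, if it exists. If $q(a)\le2$, then $E(a)<0.4587$, and (2.6) gives
$$E<0.589,\qquad DG>0.411,\qquad q>0.32\qquad\text{for } a\le x\le\tfrac12. \tag{2.7}$$

### 2.2. Two lemmas

**Lemma 2.1.** *Suppose $b$ exists and $q(b)\le\frac12$. Then $b\ge-\frac12$. If $b>\frac12$, then $\theta>1$ for all $x>b$.*

*Proof.* Let $b>\frac12$. We have $\theta(b)\ge1$ and $\theta'(b)=b\,\theta(b)>0$. Suppose $x_1>b$ is the first point where $\theta=1$.

On $[b,x_1]$ we have $2\alpha'^2-W\ge-1$. So $Dh'''\ge j:=xh''-h'$ by (2.2). Since $j(b)>0$ and $j'=xh'''$, the function $j$ stays positive. Thus $h'$ is convex, and $h(x_1)-h(b)\le\frac12(x_1-b)h'(x_1)$. At $x_1$, (2.1) now gives
$$x_1w=2q-1\le2\big(q-q(b)\big)\le4h\big(h-h(b)\big)\le2(x_1-b)w .$$
Hence $x_1\ge2b>1$. Then (2.4) gives $x_1q\theta'=q(x_1^2-1)+2(q-1)^2>0$, which contradicts the choice of $x_1$.

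If $b<-\frac12$, the reflected argument gives $\theta>1$ for $x<b$. This contradicts $\theta(a)<0$. ∎

**Lemma 2.2.** *If $q(a)=2$ and $b$ exists, then $q(b)<\frac12$ and $b>\frac12$.*

*Proof.* Suppose first that $a<0$. Then $\theta(a)=-2$ and $\theta'(a)>0$. Since $\theta\to-1$ at the tip, there is a nearest point $x_1<a$ where $\theta=-2$, and (c) applies at $x_1$.

On $[x_1,a]$ we have $\theta\le-2$ and $q\le2$. So $Dw''\ge j:=xw'-w$ by (2.5). Since $j(a)=-2a>0$ and $j'=xw''$, the function $j$ stays positive as we move left. Thus $w$ is convex, and at $x_1$,
$$-x_1w=2(2-q)=4\int_{x_1}^aw\le2(a-x_1)w .$$
Hence $x_1\le2a$, and $a^2<0.338$.

For either sign of $a$ we conclude that $a>-0.582$ and, by (2.6),
$$E(b)\ge e^{-0.338}\big(1-G(2)\big)>0.327>1-G(\tfrac12).$$
So $q(b)<\frac12$.

Now suppose $b\le\frac12$, so that $b-a<1.082$. Multiply the first equation of (2.2) by $-\alpha$ and integrate by parts:
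$$\int_a^b\alpha'^2=\int_a^b\big[(W+1)\alpha\tan\alpha+\log\cos\alpha\big]\le\int_a^b\big[(W+1)\sec\alpha-\tfrac12\big]\alpha^2 .$$
By (2.7), $\sec\alpha\le1.56\sqrt G$ and $W\sqrt G=(q+2)e^{1-q}\le4.58$. So the last bracket is at most $8.21$. Since $(\pi/1.082)^2>8.4$, this contradicts Wirtinger's inequality. ∎

### 2.3. Shooting

Define two disjoint sets of parameters $\xi<0$:

- $\xi\in\mathcal O$ if $q(a)<2$ and $h$ has at least three critical points;
- $\xi\in\mathcal G$ if $q(a)<2$, $h$ has exactly two critical points, and $0<\theta\le2$ for $x\ge b$.

Let $\xi\in\mathcal G$. For $x>b$, the function $h$ is convex and $q\cos\alpha$ is nondecreasing. So $h'$ is bounded as long as $h$ is, and therefore $h\to\infty$. By (2.1), the inverse function $x=f_\xi(r)$ of this last arc is positive for $r>1$ and satisfies
$$\frac1{2r}\le\frac{f_\xi'}{f_\xi}\le\frac r{2r^2-2}. \tag{2.8}$$
Thus $f_\xi\asymp r^{1/2}$ and $f_\xi'\asymp r^{-1/2}$. The hypersurface $\Sigma_\xi=\{|z|=h_\xi(x)\}$ is therefore properly embedded and diffeomorphic to $\mathbb R^3$.

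We cannot have $\theta>1$ for all $x>b$, because $h\cos\alpha$ would then decrease, forcing $f'_\xi=O(1/r)$. Lemma 2.1 therefore gives
$$q(b)>\tfrac12\quad\text{or}\quad|b|\le\tfrac12\qquad\text{for every }\xi\in\mathcal O\cup\mathcal G. \tag{2.9}$$

**Proposition 2.3.** *There is a compact interval $J=[\xi_-,\xi_+]\subset\mathcal G$, possibly a single point, with the following properties. The point $\xi_-$ is a limit from the left of points of $\mathcal O$. The point $\xi_+$ is a limit from the right of points outside $\mathcal O\cup\mathcal G$.*

*Proof.* The set $\mathcal O$ is open.

*Step 1: $\mathcal O$ contains all sufficiently negative $\xi$.* Let $c$ be the first point where $h=1$. Since $\theta(c)=c\,h'(c)$ is negative, $c<0$. If $c\ge\xi/2$, concavity gives $h'(c)\le2/|\xi|$. If $c<\xi/2<-2$, then (c) gives $\theta(c)>-2$, so $h'(c)\le4/|\xi|$.

Thus $E(c)\le16/\xi^2$. By (2.6), $E\to0$ uniformly on $[c,L]$ for every fixed $L$ as $\xi\to-\infty$, and also on compact subsets of $\mathbb R$. By (2.2), suitable multiples of $\alpha$ subconverge to a nonzero solution of $u''-xu'+3u=0$.

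Every such solution has at least three simple zeros. Indeed, either $u$ is a multiple of $x^3-3x$, or $u/(x^3-3x)$ has derivative $Ce^{x^2/2}(x^3-3x)^{-2}$ with $C\neq 0$, and so vanishes in each of its four intervals of definition. So $h$ has at least three critical points for very negative $\xi$. Also $q(a)\to1$.

*Step 2: $\mathcal O\cup\mathcal G$ is bounded away from $0$.* We have $(\sqrt{DG})'=-x\sin\alpha\,\sqrt G\,h'$. Integrating over $(\xi,a)$ gives $2/e\le\sqrt{G(q(a))}\le\sqrt2\,|\xi|$.

*Step 3: $\mathcal O\cup\mathcal G$ is closed.* Let $\xi_i\to\xi$ with $\xi_i\in\mathcal O\cup\mathcal G$. By (2.6), (2.7) and (2.9), $E<0.589$ on $[a_i,b_i]$.

Suppose $b_i\to\infty$ along a subsequence. Then $h_\xi$ decreases on $[a,\infty)$ to a limit $h_\infty>0$. Since $E\ge E(0)>0$ and $\liminf|h'|=0$, we have $h_\infty\ne1$. Divide (2.1) by $x$ and integrate to infinity. The integrals of $\alpha'/x$ and $h'$ converge, while that of $(2/h-2h)/x$ diverges. This is a contradiction.

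So $b$ exists and $b_i\to b$. Lemma 2.2 and (2.9) exclude $q(a)=2$, so $q(a)<2$. If $h_\xi$ has a third critical point, then $\xi\in\mathcal O$. Otherwise $\theta>0$ for $x\ge b$, by (a). For parameters in $\mathcal O$, (b) gives $\theta<2$ between the second and third critical points. Hence $\theta\le2$ in the limit, and $\xi\in\mathcal G$.

Finally, take $\xi_+=\inf\big((-\infty,0)\setminus(\mathcal O\cup\mathcal G)\big)$ and $\xi_-=\sup\big(\mathcal O\cap(-\infty,\xi_+)\big)$. ∎

## 3. The model has no non-radial Jacobi fields

**Proposition 3.1.** *Let $\xi\in\mathcal G$. Every Jacobi field on $\Sigma_\xi$ that lies in $H^1$ for the weight $e^{-x^2/2-|z|^2}$ is $O(3)$-invariant.*

*Proof.* Expand the field in spherical harmonics. A component of degree $\ell\ge1$ has the form $\psi(x)\cos\alpha\;Y_\ell(z/|z|)$, where
$$\mathcal L_\ell\psi:=(D\psi')'-x\psi'+\Big(2+\frac{2-\ell(\ell+1)}q\Big)\psi=0\qquad\text{on }(\xi,\infty).$$
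At the tip, $\psi=O(1)$ and $\psi'=O(1/h)$. Let $\mu=q\,e^{-q-x^2/2}\cos\alpha$, so that $\mu'=-x\mu/D$.

We use Sturm comparison with the weight $\mu$. The Wronskians below tend to $0$ at the tip, where $\mu=O(h^3)$. They also tend to $0$ along a sequence $x\to\infty$, because the field is in $H^1$ and the comparison functions and their derivatives grow polynomially.

**Degrees $\ell\ge2$.** Let $F=h(b)$ for $x\le b$ and $F=h$ for $x\ge b$. This function is positive and $C^1$. For $x<b$ we have $q<2$, so $\mathcal L_\ell F\le(2-4/q)F<0$. For $x>b$,
$$\mathcal L_\ell F\le\mathcal L_2h=-2\sigma\alpha'-2/h<0 .$$
On a component of $\{\psi>0\}$, the Wronskian $\mu D(\psi'F-\psi F')$ would increase strictly from a nonnegative value to a nonpositive one. The same applies to $-\psi$. So $\psi=0$.

**Degree $\ell=1$.** Suppose $\psi\ne0$ and put $\Psi=x\psi-D\psi'$. Then $\Psi'=3\psi$ and $\mathcal P\Psi=0$. For any function $F$,
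$$\big[\mu(\Psi'F-\Psi F')\big]'=-\mu\,\Psi\,\mathcal PF/D. \tag{3.1}$$
Take $F=h^{3/2}-h^{-1/2}$. By (2.5), $\mathcal PF=-(1-\frac34\sigma)F/q$. By (3.1), each nodal interval of $\Psi$ contains a zero of $F$ in its interior. Since $F$ has three zeros, **$\Psi$ has at most two zeros.**

Call an open subinterval of $(\xi,\infty)$ *unstable* if it carries a positive $C^1$, piecewise $C^2$ function $F$ such that:

- $\mathcal PF\ge0$ and $\mathcal PF\not\equiv0$;
- $F$ vanishes at those endpoints that lie in $(\xi,\infty)$;
- $F$ and $F'$ are bounded at the tip and grow polynomially at infinity.

By (3.1), every unstable interval contains a zero of $\Psi$. We reach a contradiction by finding three disjoint unstable intervals. Put $\epsilon=E(0)\le E(a)<0.46$.

*(i) Central intervals.* We claim that $(-\frac{\sqrt3}2,\frac{\sqrt3}2)$ and $(-0.925,\sqrt{7/12})$ are unstable whenever they lie in $(\xi,\infty)$.

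Let $\Phi>0$ be the first Dirichlet eigenfunction of $-\partial_x^2+x\partial_x$ on such an interval, with eigenvalue $\lambda$. This operator is conjugate to $-\partial_x^2+x^2/4-1/2$. If the interval has length $L$ and midpoint $\bar x$, a sine test function gives
$$\lambda\le\frac{\pi^2}{L^2}-\frac12+\frac14\Big(\bar x^2+\frac{L^2}{12}-\frac{L^2}{2\pi^2}\Big).$$
For the two intervals this is less than $2.82$ and $2.99$ respectively.

The function $\Phi''$ is negative at both endpoints and solves the eigenvalue equation with $\lambda-2$ in place of $\lambda$. By domain monotonicity, $\Phi''\le0$. Hence $\mathcal P\Phi\ge(3-\lambda)\Phi>0$.

*(ii) Outer intervals.* We claim that $(\xi,-c)$ and $(c,\infty)$ are nonempty and unstable if
$$\epsilon\le\min\{e^{-3c^2},(1-c^2)e^{-c^2}\}.$$
We have $\sigma\le\epsilon e^{x^2}$, which forces $\xi^2\ge3c^2$. Also
$$\mathcal P(x^2-c^2)=2-2\sigma+x^2-3c^2 .$$
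This is positive for $x^2\ge3c^2$. For $t=x^2\in[c^2,3c^2]$ it is at least $2-2\epsilon e^t+t-3c^2$, which is concave in $t$ and nonnegative at both ends. This proves the claim. In particular we may take
$$c=\tfrac{\sqrt3}2\ \text{ if }\epsilon\le0.1,\qquad c=\sqrt{7/12}\ \text{ if }\epsilon\le0.173,\qquad c=\tfrac12\ \text{ always}.$$

If $\epsilon\le0.1$, then (i) and (ii) finish the proof. **Assume from now on that $\epsilon>0.1$.**

*(iii) The interval $(\xi,a)$.* We show that either the proof is finished or $(\xi,a)$ contains an unstable interval. If $a\ge-\frac12$, this follows from (ii). So let $a<-\frac12$.

*Suppose $q(a)\le\frac32$.* Then $\epsilon\le E(a)\le0.1723$. Put $d=\min\{|a|,0.925\}$ and $t=x^2-d^2$. For $x\le-d$, (2.6) gives $\sigma\le0.1723\,e^t$. The function $F=(|x|-0.04)^2-(d-0.04)^2$ satisfies
$$\mathcal PF=2D+x^2-0.16|x|-3d^2+0.24d\ \ge\ 2(1-0.1723e^t)_++t-1.49-0.16\sqrt{t+0.856}.$$
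Let $t_1=-\log0.1723=1.758\ldots$. The right side is concave on $[0,t_1]$ and increasing afterwards. It exceeds $0.017$ at $t=0$ and $0.009$ at $t=t_1$. So $(\xi,-d)$ is unstable.

If $d=0.925$, then (i) and (ii) supply the other two intervals, and the proof is finished. Otherwise $-d=a$, as required.

*Suppose $q(a)>\frac32$.* On $(\xi,a)$ we have $w>0$ and $D'>0$. By (2.3), $(\mu Dw')'=-\mu(3w+D')<0$, so $w'<0$. Put $u=\theta+1=D(1+w')$. At a critical point of $u$ where $u>0$, (2.3) gives
$$u''=-2w'+xw''=-2w'-xuD'/D^2>0 .$$
So $u$ has no positive interior maximum. Since $u\to0$ at the tip and $u(a)<0$, we get $\theta\le-1$ on $(\xi,a)$. By (2.5), the function $F=w$ shows that $(\xi,a)$ is unstable.

*(iv) The end.* Since $G(q(b))\le1-\epsilon<0.9$, there is $b_1>b$ with $q(b_1)=\frac89$. The interval $(b_1,\infty)$ is unstable, because
$$\mathcal P\big(h-\sqrt{8/9}\big)=h+2/h-2\sqrt2\ge0 .$$

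*(v) The middle.* Let $p\in(a,b)$ be the first zero of $\theta$, and let $\beta=\alpha(b_1)$. The function $\beta-\alpha$ is positive on $[p,b_1)$, vanishes at $b_1$, and has zero derivative at $p$. We claim that
$$\mathcal P(\beta-\alpha)=3(\beta-\alpha)+W\sin\alpha\cos\alpha>0\qquad\text{on }[p,b_1].$$
This is clear on $[b,b_1]$. On $[p,b]$ it suffices that $\beta>M(W)$, where
$$M(W)=\max_{0\le t\le\pi/2}\Big(\frac W6\sin2t-t\Big)=\frac16\sqrt{W^2-9}-\frac12\arccos\frac3W\qquad(W\ge3),$$
and $M=0$ for $W\le 3$.

We have $\sin^2\beta\ge1-(1-\epsilon)/G(\frac89)$. If $q(b)\le\frac12$, then $|b|\le\frac12$ by (2.9). In that case $q(b)>0.32$ by (2.7), and $\epsilon\ge e^{-1/4}\big(1-G(q(b))\big)$ by (2.6). The claim now follows from this table.

| $q(b)$ | $W\le$ | $M(W)<$ | $\epsilon>$ | $\beta>$ |
|---|---|---|---|---|
| $(0.5,1)$ | $5$ | $0.21$ | $0.1$ | $0.29$ |
| $(0.4,0.5]$ | $6$ | $0.35$ | $0.24$ | $0.47$ |
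| $(0.32,0.4]$ | $7.25$ | $0.53$ | $0.36$ | $0.59$ |

It remains to extend a positive multiple of $\beta-\alpha$ to the left of $p$.

*If $p>\frac12$,* use $F=3t-t^3$ with $t=x+\frac12$ on $[-\frac12,\frac12]$, and $F=2$ on $[\frac12,p]$. On the first piece $\mathcal PF\ge\frac32(1-t^2)\ge0$, and on the second $\mathcal PF=6$. So $(\xi,-\frac12)$, $(-\frac12,b_1)$ and $(b_1,\infty)$ are all unstable.

*If $p\le\frac12$,* use $F=-\alpha$ on $[a,p]$. By (2.5) we need $W|\sin\alpha\cos\alpha|\le3|\alpha|$. This is clear where $q\ge1$.

Where $q<1$, the inequality $\theta\le0$ gives $2(1-q)\le\frac12h|h'|$. Hence $W-3\le|h'|/(2h)$. Moreover $3|\alpha|\ge(3+2\sigma)|\sin\alpha\cos\alpha|$, since the difference has derivative $8\sin^4\alpha$ for $\alpha>0$. So it suffices to show $|h'|/(2h)\le2\sigma$, that is, $q\sigma D\ge\frac1{16}$.

- If $|h'|\le\frac12$, then $q\ge\frac78$ and $0.2\ge\sigma\ge1-0.9/G(\frac78)>0.084$. So $q\sigma D>0.067$.
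- If $|h'|>\frac12$, then $0.2<\sigma<0.589$ by (2.7). So $|h'|<1.2$, $q>0.7$, and $q\sigma D>0.11$.

Thus $(a,b_1)$ is unstable. Together with (iii) and (iv), this again gives three disjoint unstable intervals. ∎

## 4. The high-dimensional problem and its exterior part

### 4.1. Setting

Let $m$ be large and $N\ge m^2$. All statements as $m\to\infty$ are uniform in $N$, and we suppress $N$ from the notation. Let
$$B=S^{N-1}(\sqrt N)\subset\mathbb R^m\times\mathbb R^m\times\mathbb R^m\times\mathbb R^{N-3m}.$$
Write $y=(y^{(1)},y^{(2)},y^{(3)})\in\mathbb R^{3m}$ for the first three components, and set
$$t_i=|y^{(i)}|^2,\qquad z_i=\frac{t_i-m}{2\sqrt m},\qquad r=|z|\le \frac N{\sqrt m}.$$
On $B$ we have
$$\Delta z_i=-2z_i,\qquad\langle\nabla z_i,\nabla z_j\rangle=\Big(1+\frac{2z_i}{\sqrt m}\Big)\delta_{ij}-\frac{t_it_j}{mN},\qquad\|\nabla^2z_i\|_{\rm op}\le\frac1{\sqrt m}. \tag{4.1}$$
Give $\mathbb R_x\times B$ the weight $e^{-U(x)}$, where
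$$U'(x)=\frac{2N-3}{2\sqrt N}\big(e^{x/\sqrt N}-1\big).$$
For $0\le x\le\sqrt N$,
$$\tfrac12x\le U'\le x+x^2/\sqrt N,\qquad0\le U''\le1+2x/\sqrt N. \tag{4.2}$$

A regular level set of a function $\Phi$ is weighted minimal exactly when
$$\Delta\Phi-U'\,\partial_x\Phi-\frac{\langle\nabla\Phi,\nabla|\nabla\Phi|^2\rangle}{2|\nabla\Phi|^2}=0\qquad\text{along it.} \tag{4.3}$$
For $\Phi=\Phi(x,z)$, (4.1) turns this into an equation in the four variables $(x,z)$. As $m\to\infty$, its coefficients converge smoothly on compact sets to those of the minimality equation for $e^{-x^2/2-|z|^2}$. We call this limit the case $m=\infty$. In it, $B$ is replaced by $\mathbb R^3$ with the measure $e^{-|z|^2}dz$ and the associated divergence and Laplacian, and $U'=x$.

### 4.2. The exterior problem

Put $Q=\sqrt{1+|\nabla f|^2}$ and $L_\zeta=\Delta-\nabla^2(\cdot)(\zeta,\zeta)$ for $|\zeta|\le1$. A graph $x=f$ is weighted minimal when
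$$L_{\nabla f/Q}f+U'(f)=0,\qquad\text{equivalently}\qquad\operatorname{div}(\nabla f/Q)+U'(f)/Q=0. \tag{4.4}$$

By (2.8) and the compactness of $J$, there is $K\ge1$ such that
$$K^{-1}\sqrt r<f_\xi<K\sqrt r,\qquad0<f_\xi'<K/\sqrt r\qquad(\xi\in J,\ r\ge2).$$
We choose, in this order, $R$ large, $\delta$ small and $m$ large. Fix $\gamma\in(0,1)$. Let $\mathcal B$ be the set of $\phi\in C^{2,\gamma}(\{|z|=R\})$ with
$$K^{-1}\sqrt R\le\phi\le K\sqrt R,\qquad\|\phi-\bar\phi\|_{C^{2,\gamma}}\le\delta,$$
where $\bar\phi$ is the mean of $\phi$. Call a function $f$ *tame* if $0\le f\le4K\sqrt r$ and $|\nabla f|\le1$.

**Proposition 4.1.** *For $m$ large or $m=\infty$, the following hold.*

1. *For each $\phi\in\mathcal B$, equation (4.4) has a unique tame solution on $\{r\ge R\}$ with boundary value $\phi$. It is a function of $z$. Tame solutions on $\{R\le r\le R+1\}$ are also determined by their boundary values.*
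2. *The map $T_m:\mathcal B\to C^{2,\gamma}$, $\phi\mapsto f|_{r=R+1}$, is continuous and has precompact image. Moreover $T_m\to T_\infty$ uniformly.*
3. *The map $T_\infty$ is $C^1$ in the interior of $\mathcal B$. Its derivative sends $\dot\phi$ to $v|_{r=R+1}$, where $v$ is the unique weighted $H^1$ solution of the linearized equation on $\{r\ge R\}$ with boundary value $\dot\phi$. The linearized Dirichlet problem on $\{R\le r\le R+1\}$ also has at most one solution.*

*Proof.* Put $\rho=\sqrt r$. By (4.1), for $r\ge1$ and with absolute constants,
$$|\nabla r|^2\le1+2r/\sqrt m,\qquad L_\zeta r=-2r+O(1),\qquad L_\zeta\rho=-\rho+O(1/\rho),\qquad\rho/\sqrt N\le m^{-1/4}. \tag{4.5}$$

*Uniqueness.* Let $\eta=1/R+2/\sqrt m$. If $u$ vanishes on $\{r=R\}$, then integrating over $\{r\ge R\}$ gives
$$\int ru^2\le-\int u^2\Delta r=2\int u\,\langle\nabla u,\nabla r\rangle .$$
Since $|\nabla r|^2\le\eta r$, Cauchy–Schwarz yields $\int ru^2\le4\eta\int|\nabla u|^2$.

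The difference $d$ of two tame solutions satisfies
$$\operatorname{div}(\mathsf a\nabla d)+\mathsf b\cdot\nabla d+\mathsf c\,d=0,\qquad\tfrac13\le\mathsf a\le1,\quad|\mathsf b|\le8K\sqrt r,\quad|\mathsf c|\le3 .$$
The linearized equation at a tame solution has the same form. For $u$ as above,
$$\int\big(\langle\mathsf a\nabla u,\nabla u\rangle-u\,\mathsf b\cdot\nabla u-\mathsf c\,u^2\big)\ge\big(\tfrac13-16K\sqrt\eta-12\eta\big)\int|\nabla u|^2\ge\tfrac14\int|\nabla u|^2. \tag{4.6}$$
This proves all the uniqueness statements. In particular, for finite $m$ the solution is invariant under $O(m)^3\times O(N-3m)$, so it is a function of $z$.

*Barriers for finite $m$.* Extend $\phi$ to $\tilde\phi=\bar\phi+\chi(r)(\phi-\bar\phi)(Rz/r)$, where $\chi$ is a cutoff with $\chi(R)=1$ and $\chi=0$ for $r\ge R+1$. For $\delta$ small, $|\tilde\phi-\bar\phi|$, $|\nabla\tilde\phi|$ and $|L_\zeta\tilde\phi|$ are all at most $\frac1{10}$. Put $\kappa=16K^2/\sqrt N$ and
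$$f^-=\tilde\phi,\qquad f^+=\tilde\phi+3K(\rho-\sqrt R)+\kappa(r-R).$$
For large $m$ we have $0<f^-\le f^+\le4K\rho\le\sqrt N$. Hence $U'(f^+)\le f^++\kappa r$. By (4.2) and (4.5),
$$L_\zeta f^++U'(f^+)\le\tfrac15+\frac{CK}{\sqrt R}-2K\sqrt R+\kappa(C-R)<0,\qquad L_\zeta f^-+U'(f^-)>0 .$$

For $\tau\in(0,1]$, let $f^\pm_\tau$ be the barriers built from $\phi_\tau=\bar\phi+\tau(\phi-\bar\phi)$. They satisfy the same strict inequalities with $\tau U'$ in place of $U'$. Consider
$$L_{\nabla f/Q}f+\tau U'([f]_\tau)=0,\qquad f|_{r=R}=\phi_\tau, \tag{4.7}$$
where $[f]_\tau$ is $f$ truncated to lie between $f_\tau^-$ and $f_\tau^+$. Evaluating at a positive maximum of $f-f_\tau^+$ or of $f_\tau^--f$ shows that any solution lies between the barriers. So the truncation is inactive, and $|\nabla f|\le\frac12$ on $\{r=R\}$.

*Gradient estimate.* Let $\Delta_*$ be the drift Laplacian of the graph for the weight $e^{-\tau U}$, and let $\nu_x=1/Q$. Since $\partial_x$ is parallel and $\mathrm{Ric}_B=1-2/N$, the Jacobi equation gives
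$$\Delta_*\nu_x=\big[(\tau U''-1+2/N)(1-\nu_x^2)-|A|^2\big]\nu_x .$$
By (4.2), $\Delta_*\log Q\ge-9K\rho/\sqrt N$. Also $\Delta_*\rho=L_{\nabla f/Q}\,\rho<-\frac9{10}\rho$. So $\log Q-10K\rho/\sqrt N$ has no interior maximum, and
$$\log Q\le\tfrac12\log\tfrac54+10Km^{-1/4}<\tfrac12\log2 .$$
Thus every solution of (4.7) is tame.

*Existence.* At $\tau=0$, the problem (4.7) with frozen coefficients always has the solution $\bar\phi$. The Hölder gradient estimate and the Leray–Schauder theorem [GT, Chapters 11 and 13] now give a solution at $\tau=1$, for each large finite $m$.

*The limit.* On each set $\{R\le|z|\le R'\}$, tame solutions satisfy uniformly elliptic equations in three variables, with coefficients controlled independently of large $m$. So they obey uniform $C^{2,\gamma}$ estimates up to $\{|z|=R\}$, and uniform interior estimates of all orders.

A subsequential limit as $m\to\infty$ is a tame solution for $m=\infty$. This completes (1). Since $\mathcal B$ is compact in $C^2$, these estimates and uniqueness also give (2).

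For (3), let $\phi_i\ne\phi_i'$ both tend to $\phi$, with solutions $f_i$ and $f_i'$. Put $d_i=(f_i-f_i')/\|\phi_i-\phi_i'\|_{C^{2,\gamma}}$. Subtract a compactly supported extension of the boundary values and apply (4.6). This bounds $d_i$ in $H^1$.

Along a subsequence, the boundary values of $d_i$ converge in $C^2$, and $d_i$ converges smoothly in the interior. The limit is the $H^1$ solution of the linearized equation with the limiting boundary value. So $T_\infty$ is strictly differentiable at every interior point, with the stated derivative. Hence it is $C^1$. ∎

## 5. Matching

For $\xi$ near $J$, we still have $q(a)<2$, and $h_\xi$ has exactly two critical points before it reaches the value $R+2$. Its third arc is a graph $x=f_\xi(r)$. We extend $f_\xi$ as the maximal solution of the radial equation
$$(\arctan f')'=(2r-2/r)f'-f. \tag{5.1}$$
By uniqueness, $T_\infty$ maps constants to constants. Define
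$$g(\xi)=f_\xi(R+1)-T_\infty\big(f_\xi(R)\big).$$
For $\xi\in J$ the function $f_\xi$ is tame, so $g=0$ on $J$.

**Lemma 5.1.** *Let $\xi$ be near $J$. If $\xi\in\mathcal O$, then $g(\xi)>0$. If $\xi\notin\mathcal O\cup\mathcal G$, then $g(\xi)<0$.*

*Proof.* Let $f_*$ be the tame radial solution with $f_*(R)=f_\xi(R)$. Then $f_*'>0$. Otherwise (5.1) and $f_*\ge0$ would force $f_*'$ to become negative and unbounded.

Put $d=f_\xi-f_*$ and $\omega=\arctan f_\xi'-\arctan f_*'$. Suppose $\omega(R)>0$. As long as $\omega>0$, we have $d'\ge\omega$, $d\ge0$, and
$$(\omega-d)'=(2r-2/r-1)d'-d\ge\omega-d .$$
So $\omega>d\ge0$ persists. The case $\omega(R)<0$ is symmetric, and $\omega(R)=0$ gives $d\equiv0$. Hence $d'$ has a constant sign, which is the sign of $g(\xi)=d(R+1)$.

If $\xi\in\mathcal O$, then $f_\xi'\to+\infty$ at the third critical point of $h_\xi$. So $g(\xi)>0$.

If $\xi\notin\mathcal O\cup\mathcal G$, then by (a) and (b) the third arc is convex and eventually has $\theta>2$. Suppose $f_\xi'$ stayed positive. Then $f_\xi$ would be concave and defined for all $r\ge R$, and $q\cos\alpha$ would eventually decrease. This gives $f_\xi'=O(r^{-2})$. By (5.1), $(\arctan f_\xi')'\le-f_\xi(R)/2$ for large $r$, which is impossible. So $f_\xi'$ vanishes somewhere, and there $d'<0$. ∎

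Let $\mathbb D=\{|z|\le R+1\}$. Parametrize the hypersurface $|z|=h_\xi(x)$, from the tip to radius $R+1$, by $O(3)$-equivariant embeddings $\iota_\xi:\mathbb D\to\mathbb R^4$. Choose equivariant transversal vector fields $V_\xi$ along them. We take both to be smooth in $\xi$, with
$$\iota_\xi(z)=(f_\xi(|z|),z),\qquad V_\xi=\partial_x\qquad\text{for }|z|\ge R-1 .$$
For small $u\in C^{2,\gamma}(\mathbb D)$, let $\Sigma_{\xi,u}$ be the image of $\iota_\xi+uV_\xi$.

**Proposition 5.2.** *There is $m_0$ such that, for all $m\ge m_0$ and $N\ge m^2$, the space $\mathbb R\times B$ contains a smooth closed embedded weighted minimal hypersurface $S$ of the following form.*

- *Over $\{r\ge R\}$, it is the graph of a tame function of $z$.*
- *Over $\{r\le R+1\}$, it is the preimage under $(x,z)$ of some $\Sigma_{\xi,u}$.*

*By increasing $m_0$, we can make $\operatorname{dist}(\xi,J)$ and $\|u\|_{C^{2,\gamma}}$ as small as we wish.*

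*Proof.* Let $\mathcal H_m(\xi,u)\in C^{0,\gamma}(\mathbb D)$ be the weighted mean curvature of the preimage of $\Sigma_{\xi,u}$. By §4.1, $\mathcal H_m$ and its $u$-derivative converge uniformly to those of $\mathcal H_\infty$. For $t\in\mathbb R$ define
$$\mathcal F_m(\xi;u,t)=\Big(\mathcal H_m(\xi,u),\ \ (f_\xi+u)|_{R+1}-T_\infty\big((f_\xi+u)|_R\big)-t,\ \ u(0)\Big).$$
This takes values in $C^{0,\gamma}(\mathbb D)\times C^{2,\gamma}(\partial\mathbb D)\times\mathbb R$. Note that $\mathcal F_\infty(\xi;0,g(\xi))=0$.

*The linearization.* We claim that $D_{(u,t)}\mathcal F_\infty(\xi;0,0)$ is invertible for $\xi\in J$. It is a compact perturbation of a Dirichlet problem, with one extra unknown and one extra equation. So it is Fredholm of index zero. It commutes with $O(3)$, so we may treat each spherical harmonic component of a kernel element $(u,t)$ separately.

A regular radial Jacobi field that vanishes at the tip is zero. Then $t=0$ as well.

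For a non-radial component $u$, let $v$ be the exterior $H^1$ solution with $v=u$ on $\{r=R\}$. The boundary condition says that $v=u$ on $\{r=R+1\}$ too. By Proposition 4.1(3), $u=v$ on the annulus between. So $u$ and $v$ together define an $H^1$ Jacobi field on $\Sigma_\xi$. It vanishes by Proposition 3.1. This proves the claim.

*The reduced problem.* Apply the implicit function theorem uniformly along the compact set $J$. For $\xi$ near $J$, small $e\in C^{2,\gamma}(\partial\mathbb D)$ and large $m$, the equation
$$\mathcal F_m(\xi;u,t)=(0,e,0)$$
has a locally unique solution $(u,t)$. It is continuous in $(\xi,e)$ and satisfies
$$\|u\|_{C^{2,\gamma}}+|t-g(\xi)|\le C\|e\|+o(1)\qquad(m\to\infty).$$

By Proposition 2.3 and Lemma 5.1, there are $\xi_1<\xi_-$ and $\xi_2>\xi_+$, as close to $J$ as we like, with $g(\xi_1)>0>g(\xi_2)$. Fix $e_0>0$ so small that, for $\|e\|\le e_0$ and large $m$, we have $t>0$ at $\xi_1$ and $t<0$ at $\xi_2$.

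Let $\Pi$ be the nearest-point projection of $\mathbb R$ onto $[\xi_1,\xi_2]$, and consider
$$(\xi,e)\longmapsto\Big(\Pi(\xi+t),\ (T_m-T_\infty)\big((f_\xi+u)|_R\big)\Big).$$
By Proposition 4.1(2), for large $m$ this is a continuous self-map of $[\xi_1,\xi_2]\times\{\|e\|\le e_0\}$ with precompact image. Schauder's theorem gives a fixed point. The signs of $t$ at the endpoints force $t=0$ there.

At the fixed point, $\mathcal H_m(\xi,u)=0$ and $(f_\xi+u)|_{R+1}=T_m\big((f_\xi+u)|_R\big)$. By Proposition 4.1(1), $f_\xi+u$ agrees with the exterior solution on $\{R\le r\le R+1\}$. So the two pieces form a closed embedded hypersurface. It is smooth by elliptic regularity. ∎

We record two properties of $\Sigma_{\xi,u}$, valid when $u$ is small in $C^2$.

**(P1)** *The set where $\partial_x$ is tangent to $\Sigma_{\xi,u}$ consists of two embedded 2-spheres, across which $\nu_x$ changes sign.* This holds because $a$ and $b$ are nondegenerate critical points of $h_\xi$.

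**(P2)** *Inside $\mathbb R\times\mathbb D$, the disk $\Sigma_{\xi,u}$ is smoothly isotopic to a graph over $\mathbb D$, by an isotopy that is fixed over $\{r\ge R\}$.* To see this, first cut $u$ off so that it vanishes on $\{|z|\le R-1\}$. Then, on $[\xi,f_\xi(R-1)]$, interpolate linearly between $h_\xi$ and a function with positive derivative that agrees with $h_\xi$ near both ends.

## 6. Proofs of the theorems

### Proof of Theorem A

Fix $m\ge m_0$ and put $k=3m$. Suppose $n+1=2l$ is divisible by $2^k=8^m$. Put $N=l+1$, so that $N\ge m^2$ and $n=2N-3$.

*The Clifford map.* There are symmetric matrices $P_1,\dots,P_k$ on $\mathbb R^{2l}$ with $P_iP_j+P_jP_i=2\delta_{ij}$. For example, take
$$P_i=\begin{pmatrix}1&0\\0&-1\end{pmatrix}^{\otimes(i-1)}\otimes\begin{pmatrix}0&1\\1&0\end{pmatrix}\otimes I .$$
These matrices are traceless. For a unit vector $\omega$, the vectors $P_i\omega$ are orthonormal.

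On $\hat B=\{2\sqrt N\,\omega:\omega\in S^n\}$ define $\hat y_i=\sqrt N\,\langle P_i\omega,\omega\rangle$. Then $|\hat y|^2\le N$ and
$$\Delta\hat y_i=-\frac{N-1}N\,\hat y_i,\qquad\langle\nabla\hat y_i,\nabla\hat y_j\rangle=\delta_{ij}-\frac{\hat y_i\hat y_j}N. \tag{6.1}$$
The coordinate functions $y_1,\dots,y_k$ on $B$ satisfy exactly the same identities.

*The lift.* The hypersurface $S$ of Proposition 5.2 is locally the zero set of a smooth function $\Phi(x,y)$. Over $\{r<R+1\}$ this is clear. Over $\{r>R\}$ take $\Phi=x-f$. The function $f$ is $O(N-k)$-invariant, so it is a smooth function of $y$ by Whitney's theorem on even functions.

Let $\hat S\subset\mathbb R\times\hat B$ be given by $\Phi(x,\hat y)=0$. By (6.1), both $|\nabla\Phi|^2$ and the left side of (4.3) are given by the same functions of $(x,y)$ in the two spaces. So $\hat S$ is smooth, closed, embedded, and minimal for the weight $e^{-U}$.

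Identify $\mathbb R\times\hat B$ with $\mathbb R^{n+1}\setminus\{0\}$ by
$$X=\sqrt n\,e^s\omega,\qquad s=\frac x{2\sqrt N}.$$
This map is conformal. It turns the Gaussian area element of a hypersurface into a constant multiple of $e^{ns-ne^{2s}/2}$ times the product area element. That weight is a constant multiple of $e^{-U(x)}$. Hence $\hat S$ is a self-shrinker.

*Topology.* By (4.1) and (6.1), the map $z(\hat y)$ is a proper submersion over $\{|z|<R+2\}$. So the isotopy in (P2) lifts, and $\hat S$ is isotopic to a radial graph over $S^n$. It is therefore isotopic to the round sphere.

By (P1), $\langle X,\nu\rangle=H$ changes sign on $\hat S$. So $\hat S$ is not round.

*Non-congruence.* We show that the set $\{H=0\}$ determines $m$. The map $z(\hat y)$ is a trivial bundle over $\{|z|<R+2\}$, and $\hat y$ is a trivial bundle over the open ball of radius $\sqrt N$. By (P1), the set $\{H=0\}$ is therefore diffeomorphic to two copies of
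$$S^2\times(S^{m-1})^3\times M,\qquad M=\hat y^{-1}(0).$$
Write $\omega=\omega_++\omega_-$ according to the eigenspaces of $P_1$. Then $M$ is given by $|\omega_+|=|\omega_-|$ and $\omega_-\perp P_i\omega_+$ for $2\le i\le k$. So $M$ is an $S^{l-k}$-bundle over $S^{l-1}$, and $l-k>m$.

Hence the first degree above $2$ in which $\{H=0\}$ has nonzero homology is $m-1$. If $8^{m_0+j}$ divides $n+1$, the choices $m=m_0,\dots,m_0+j$ give pairwise non-congruent examples. ∎

### Proof of Theorem B

Fix $m\ge m_0$ and let $N\to\infty$ in Proposition 5.2. Regard $S$ as a hypersurface in the variables $(x,y)\in\mathbb R\times\mathbb R^{3m}$. By the identities (6.1) for $y$, and since $U'\to x$, equation (4.3) converges smoothly on compact sets to the shrinker equation in $\mathbb R^{3m+1}$.

Along a subsequence, $\xi$ converges and $u$ converges in $C^2$. The exterior graphs are tame, so by interior estimates they subconverge smoothly on compact subsets of $\{r>R\}$. The limit is a smooth properly embedded shrinker $\Sigma$. Outside the compact set $\{r\le R\}\subset\mathbb R^{3m}$, it is a graph with gradient at most $1$.

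By (P2), $\Sigma$ is isotopic to an entire graph, so it is diffeomorphic to $\mathbb R^{3m}$. By (P1), it is not flat.

Over any fixed annulus in $\mathbb R^{3m}$, the flow $\sqrt{-2t}\,\Sigma$ is a bounded graph with bounded gradient as $t\uparrow0$. The interior estimates of [EH] show that it converges smoothly there. The limit is dilation invariant, so $\Sigma$ is asymptotically conical.

The products $\Sigma\times\mathbb R$ and $\Sigma\times\mathbb R^2$ cover the remaining dimensions. ∎
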